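# A short proof of the Kahn–Zhao theorem by differentiation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The independence polynomial of a $d$-regular graph on $n$ vertices is at most $(2(1+\lambda)^d-1)^{n/2d}$ for all $\lambda\ge 0$. We prove this theorem of Kahn, Galvin–Tetali and Zhao by a half-page induction that uses only the formula for the derivative of the independence polynomial and the two-term AM–GM inequality. Separately, we show that the same induction can be run coefficient by coefficient. This proves Kahn's conjecture on independent sets of a fixed size, previously known for $n$ large in terms of $d$.

## 1. Introduction

Graphs are finite and simple, and $d\ge1$ is a fixed integer. For a vertex $v$, write $d_v$ for its degree, $N(v)$ for its set of neighbours, and $N[v]=N(v)\cup\{v\}$. The independence polynomial of $G$ is
$$P_G=P_G(\lambda)=\sum_{I\text{ independent in }G}\lambda^{|I|}.$$

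**Theorem 1** (Zhao [14]). *For every $d$-regular graph $G$ on $n$ vertices and every $\lambda\ge0$,*
$$P_G(\lambda)\le P_{K_{d,d}}(\lambda)^{n/2d}=\bigl(2(1+\lambda)^d-1\bigr)^{n/2d}.$$

The case $\lambda=1$ was conjectured by Alon [1] and Kahn [9].

### Known proofs

We know of three routes to Theorem 1. The first two are the simplest, and both are presented in the survey [15].

1. **Reduction to bipartite graphs.** Zhao [14] uses a swapping bijection to show that $P_G^2\le P_{G\times K_2}$, and then quotes the bipartite case. That case was proved with Shearer's entropy inequality by Kahn [9, 10] for $\lambda\ge1$, and by Galvin and Tetali [7] for all $\lambda$. Lubetzky and Zhao [11] replaced entropy by Finner's generalized Hölder inequality [6].

2. **The occupancy method.** Davies, Jenssen, Perkins and Roberts [3] prove the stronger statement that $K_{d,d}$ maximizes $P_G'/(nP_G)$, and integrate. They condition a random independent set on its part outside the neighbourhood of a random vertex, compute its density in two ways, and solve the resulting linear program. Graphs with triangles need a further inequality, which compares every graph on at most $d$ vertices with the edgeless graph.

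3. **Deleting one vertex at a time.** Sah, Sawhney, Stoner and Zhao [12], following Galvin and Zhao [8], prove a stronger bound for irregular graphs from the recurrence $P_G=P_{G-v}+\lambda P_{G-N[v]}$. They use the swapping bijection, Hölder's inequality and several technical analytic inequalities.

### What is new

Section 2 gives a complete proof of Theorem 1 whose induction step is a single chain of two inequalities. It quotes nothing beyond AM–GM. There is no reduction to bipartite graphs, no entropy or Hölder-type inequality, no probability and no local optimization problem. There are no cases, and triangles need no attention. The only structural estimate is that deleting $N[v]$ removes at most $d\cdot d_v$ edges.

Sections 3 and 4 are by-products and are not needed for Theorem 1. Section 3 reads off the known equality cases. Section 4 proves the following conjecture of Kahn [9], a weaker form of which is posed in [14].

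**Theorem 2.** *Let $2d$ divide $n$. For every $k$, a $d$-regular graph on $n$ vertices has at most as many independent sets of size $k$ as the disjoint union of $n/2d$ copies of $K_{d,d}$.*

Davies, Jenssen and Perkins [2], building on [4], proved this for $n$ sufficiently large in terms of $d$. To our knowledge it is new for general $n$.

### Borrowed ideas

The derivative identity (2) below is standard. Deleting a closed neighbourhood and averaging over its centre goes back to Shearer [13], and Davies, Sandhu and Tan [5] use this for lower bounds in the hard-core model. Bounding a derivative and then integrating is the strategy of [3]. Passing to irregular graphs to allow induction is the strategy of [8, 12].

Inequality (1) below can also be deduced from the main result of [12] and the power mean inequality. Our contribution is the observation that (1) proves itself by induction once it is differentiated.

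## 2. Proof of Theorem 1

Define the following functions of $\lambda\ge 0$:
$$q=1+\lambda,\qquad K=2q^d-1,\qquad t=\bigl(K/q^{2d}\bigr)^{1/d^2}.$$
Since $q^{2d}-K=(q^d-1)^2$, we have $0<t\le1$. We prove by induction on $n$ that *every graph $G$ with $n$ vertices, $m$ edges and maximum degree at most $d$ satisfies*
$$P_G\le q^n\,t^m\qquad\text{for all }\lambda\ge0. \tag{1}$$
If $G$ is $d$-regular, then $m=nd/2$ and $q^nt^m=K^{n/2d}$, so (1) gives Theorem 1.

Both sides of (1) equal $1$ when $n=0$, and also when $\lambda=0$. So let $n\ge1$. It suffices to compare the derivatives of the two sides. Counting pairs $(v,I)$ with $v\in I$, each with weight $\lambda^{|I|-1}$, gives
$$P_G'=\sum_v P_{G-N[v]}. \tag{2}$$
The graph $G-N[v]$ has $n-1-d_v$ vertices. It has at least $m-d\,d_v$ edges, because every deleted edge meets $N(v)$.

Put $x=q^d/K$. The definition of $t$ gives $(qt^d)^{-1}=x^{1/d}$ and $qt'/t=\frac2d(x-1)$. Therefore
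$$
\begin{aligned}
P_G'&\le\sum_v q^{\,n-1-d_v}\,t^{\,m-d\,d_v} &&\text{by (2), induction and } t\le1\\
&=q^{n-1}t^m\sum_v x^{d_v/d}\\
&\le q^{n-1}t^m\sum_v\Bigl(1+\frac{d_v}{d}(x-1)\Bigr) &&\text{by AM–GM, as } 0\le d_v/d\le1\\
&=q^{n-1}t^m\Bigl(n+\frac{2m}{d}(x-1)\Bigr)=(q^nt^m)'.
\end{aligned} \tag{3}
$$
This proves (1), and with it Theorem 1. ∎

## 3. Two remarks

**Why it works.** When $d^2$ divides $m$, the function $q^nt^m$ is the independence polynomial of $m/d^2$ copies of $K_{d,d}$ together with $n-2m/d$ isolated vertices. This family of graphs is closed under deleting a closed neighbourhood, so an induction based on (2) loses nothing on it. For $d\geq 2$ the family is not closed under deleting a single vertex. This is why the recurrence used in [8, 12] needs a more elaborate induction hypothesis.

**Equality.** *For $\lambda>0$, equality holds in (1) exactly when every component of $G$ is $K_{d,d}$ or a single vertex.*

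These graphs clearly give equality. Conversely, suppose equality holds at $\lambda_0>0$. By (3), the difference $q^nt^m-P_G$ is nondecreasing, so it vanishes on $[0,\lambda_0]$. Hence both inequalities in (3) are tight on $(0,\lambda_0)$, where $t<1$ and $x<1$.

Tightness of the second inequality forces every degree to be $0$ or $d$. Tightness of the first forces each $N(v)$ to be independent and each $G-N[v]$ to attain equality in (1). So $G-N[v]$ also has only degrees $0$ and $d$.

A vertex at distance two from $v$ loses a neighbour when $N[v]$ is deleted. It therefore loses all $d$ of them, and its neighbourhood is $N(v)$. Thus the component of any non-isolated vertex $v$ is complete bipartite and $d$-regular.

## 4. Independent sets of a fixed size

To prove Theorem 2 we repeat the induction with $q^nt^m$ replaced by a polynomial that is piecewise linear in the number of edges.

For polynomials in $\lambda$, write $F\preceq H$ if $H-F$ has nonnegative coefficients. Call a sequence of polynomials *convex* if each coefficient forms a convex sequence. For example, $(q^\ell)_{\ell\ge0}$ is convex, since its second differences are $\lambda^2q^\ell$.

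Keep $q$ and $K$ as above, and put $u=(q^d-1)/d\succeq0$. Then
$$K=q^d+du=1+2du,\qquad u'=q^{d-1},\qquad K'=2dq^{d-1}.$$

### The comparison polynomials

Call a pair of integers $(s,j)$ *admissible* if $s\ge0$ and $-\min(s,d)\le j\le s$. For each such pair we define a polynomial $f(s,j)$ with constant term $1$.

Set $f(0,0)=1$. For $s\ge1$ and $j\le d$, set
$$f(s,j)=q^s+\frac jc\,(q^s-q^{s-c}),\qquad c=\min(s,d). \tag{4}$$
For $j>d$, write $j=da+i$ and $s=da+r$ with $1\le i\le d$, so that $a\ge1$ and $r\ge i$. Set
$$f(s,j)=\begin{cases}K^aq^{r-d}(q^d+iu)&\text{if } r\ge d,\\ K^{a-1}q^r(K+2iu)&\text{if } r<d.\end{cases} \tag{5}$$

When $s\ge d$, formula (4) is the first line of (5) with $a=0$, $i=j$ and $r=s$. It follows that
$$f(s,da)=K^aq^{s-da}\qquad(0\le da\le s). \tag{6}$$
This is also the value that either line of (5) gives at $i=0$.

*For fixed $s$, the sequence $j\mapsto f(s,j)$ is convex.* Indeed, it is linear on the range $j\le d$ and on each block $da\le j\le\min(s,da+d)$. On a block with $a\ge1$, its slope is $uK^aq^{r-d}$ or $2uK^{a-1}q^r$. On the preceding block its slope is $uK^{a-1}q^r$. Since $K\succeq q^d$, the slopes are coefficientwise nondecreasing.

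**Proposition 3.** *Let $(s,j)$ be admissible. If $G$ has $s+j$ vertices, at least $dj$ edges and maximum degree at most $d$, then $P_G\preceq f(s,j)$.*

Theorem 2 is the case $s=j=n/2$, where $f(s,j)=K^{n/2d}$ by (6).

### Proof of Proposition 3

We use induction on $s$. The case $s=0$ is trivial. If $j\le0$, then $P_G\preceq q^{s+j}\preceq f(s,j)$, by (4) and the convexity of $(q^\ell)$.

Let $j\ge1$. Deleting edges destroys no independent set, so we may assume that $G$ has exactly $dj$ edges. Then $\sum_v d_v=2dj$. In particular, $G$ is $d$-regular if $j=s$.

The graph $G-N[v]$ has $(s-1)+(j-d_v)\ge0$ vertices and at least $d(j-d_v)$ edges. Also $-d\le j-d_v\le s-1$, so $(s-1,j-d_v)$ is admissible. By (2) and induction,
$$P_G'\preceq S:=\sum_v f(s-1,j-d_v).$$
Both $P_G$ and $f(s,j)$ have constant term $1$, so it suffices to prove $S\preceq f(s,j)'$.

**Suppose $s\le d$.** By (4), we have $f(s-1,\ell)=q^{s-1}+\ell w$ for a polynomial $w\succeq0$ that does not depend on $\ell$. (Take $w=0$ if $s=1$.) Since $s+j\le 2d$,
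$$S=(s+j)q^{s-1}+j(s+j-2d)\,w\preceq(s+j)q^{s-1}=f(s,j)'.$$

**Suppose $s>d$.** Convexity now takes the place of AM–GM:
$$f(s-1,j-d_v)\preceq\Bigl(1-\frac{d_v}d\Bigr)f(s-1,j)+\frac{d_v}d\,f(s-1,j-d).$$
If $j=s$, the undefined term $f(s-1,j)$ has coefficient zero, here and below, and is omitted. Summing over $v$, we see that it suffices to prove
$$D:=f(s,j)'-(s-j)\,f(s-1,j)-2j\,f(s-1,j-d)\succeq0.$$

Write $j=da+i$ and $s=da+r$ with $1\le i\le d$, now allowing $a=0$. Put $A=q^d+iu$ and $B=K+2iu$. Then
$$A'=(d+i)q^{d-1},\qquad B'=2A',\qquad K-A=(d-i)u,\qquad q^dB-KA=iu.$$
The definitions give the following values.

| Case | $f(s,j)$ | $f(s-1,j)$ | $f(s-1,j-d)$ |
|---|---|---|---|
| 1. $a=0$ (so $r>d$) | $q^{r-d}A$ | $q^{r-d-1}A$ | $q^{r-d-1}(A-du)$ |
| 2. $a\ge1$, $r>d$ | $K^aq^{r-d}A$ | $K^aq^{r-d-1}A$ | $K^{a-1}q^{r-1}A$ |
| 3. $a\ge1$, $r=d$ | $K^aA$ | $K^{a-1}q^{d-1}B$ | $K^{a-1}q^{d-1}A$ |
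| 4. $a\ge1$, $r<d$ | $K^{a-1}q^rB$ | $K^{a-1}q^{r-1}B$ | $K^{a-1}q^{r-1}A$ |

We substitute these into $D$, using $s-j=r-i$ and $2j=2da+2i$. In Cases 2 and 3, differentiating the factor $K^a$ contributes exactly $2da\,f(s-1,j-d)$, which cancels.

*Case 1.*
$$D=q^{r-d-1}\bigl[(d+i)q^d-(d-i)A-2i(A-du)\bigr]=i(d-i)\,u\,q^{r-d-1}.$$

*Case 2.*
$$
\begin{aligned}
D&=K^{a-1}q^{r-d-1}\bigl[(d+i)q^dK-(d-i)AK-2iq^dA\bigr]\\
&=K^{a-1}q^{r-d-1}\bigl[2iq^d(K-A)-i(d-i)uK\bigr]\\
&=i(d-i)\,u\,K^{a-1}q^{r-d-1}.
\end{aligned}
$$

*Case 3.*
$$D=K^{a-1}q^{d-1}\bigl[(d+i)K-(d-i)B-2iA\bigr]=0.$$

*Case 4.*
$$
\begin{aligned}
D&=K^{a-1}q^{r-1}\bigl[iB-2(d+i)(A-q^d)\bigr]+2d(a-1)K^{a-2}q^{r-1}\bigl[q^dB-KA\bigr]\\
&=i\,K^{a-1}q^{r-1}+2d(a-1)\,i\,u\,K^{a-2}q^{r-1},
\end{aligned}
$$
where the last term is absent if $a=1$.

In every case $D\succeq0$. This proves Proposition 3 and Theorem 2. ∎
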